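\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\indt}{\mathrm{ind}^{\mathrm{top}}}
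\newcommand{\HH}{\mathcal{H}}

\title{Torsion Homology and Bordism Classes of Positive Scalar Curvature Metrics on Manifolds with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a secondary index for positive scalar curvature metrics with values in the equivariant $K$-homology of the classifying space for proper actions. It exists for every countable group and is natural for all homomorphisms. As an application, we bound the rank of the relative psc bordism group of any homomorphism from below by its homology with coefficients in the torsion elements. The bound holds in every dimension and needs no Baum--Connes or Novikov hypothesis. In particular, a spin manifold of dimension $4k+3\geq 7$ with a collared psc metric has infinitely many bordism classes of such metrics, even modulo diffeomorphisms, as soon as some torsion element of its fundamental group is not conjugate to the image of a torsion element from the boundary.
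\end{abstract}

\section{Introduction}

Torsion in the fundamental group is the basic source of positive scalar curvature (psc) metrics which are not bordant to one another. For manifolds with boundary this was shown by Cecchini, Seyedhosseini and Zenobi \cite{CSZ20}. Let $M$ be a compact spin $n$-manifold with boundary $N$ which carries a collared psc metric, and let $\varphi\colon\Lambda\to\Gamma$ be the map $\pi_1(N)\to\pi_1(M)$. They assume that $n=4k+3\geq7$ and that some nontrivial finite cyclic subgroup of $\Gamma$ meets the normal closure of $\varphi(\Lambda)$ trivially. They conclude that there are infinitely many bordism classes of collared psc metrics, even modulo diffeomorphisms. Their invariant is one real number, and it vanishes if this normal closure is all of $\Gamma$.

Here we prove that for every homomorphism $\varphi$ of countable groups and every $n$,
\begin{equation}\label{eq:main}
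\operatorname{rank}\,\ker\big(\Pos^{\mathrm{Spin}}_n(\mathrm B\varphi)\to\Omega^{\mathrm{Spin}}_n(\mathrm B\varphi)\big)\ \geq\ \sum_{j\geq2}\dim H_{n+1-2j}(\varphi;F_0^j)
\end{equation}
(Theorem~\ref{thm:rank}). The coefficients $F_0^j$ are the complex linear combinations of elements of finite order which have coefficient sum zero and parity $(-1)^j$ under inversion. For $n\geq6$, all these classes are realised by metrics on the given manifold (Theorem~\ref{thm:geom}). The summand of degree zero already gives the conclusion of \cite{CSZ20} whenever some torsion element of $\Gamma$ is not conjugate to the image of a \emph{torsion} element of $\Lambda$. For example, $\Lambda$ may be torsion-free and $\varphi$ surjective. Corollary~\ref{cor:explicit} lists explicit conditions for all four residues of $n$ modulo $4$.

For closed manifolds, the subject begins with Botvinnik and Gilkey \cite{BG95}, who treated finite groups. Piazza and Schick \cite{PS07} found an element of infinite order in dimensions $4k+3$ for every group with torsion. Larger ranks were obtained under hypotheses on the group in \cite{WY15,XY17,BZ18}. The strongest such result is due to Xie, Yu and Zeidler \cite{XYZ17}. It is the absolute case of \eqref{eq:main}, under the assumption that the Baum--Connes assembly map is rationally injective. According to \cite{OAI26b}, rational injectivity of the reduced assembly map fails for some groups. On the other hand, closed oriented psc manifolds have recently been shown to be rationally inessential \cite{OAI26a}. Building on this, Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ26} proved that the Dirac class of a closed spin psc manifold vanishes in $KO^\Gamma_*(\underline E\Gamma)$. Their theorem concerns free actions on manifolds without boundary, so rationally it does not see the summands in \eqref{eq:main}. To our knowledge, \eqref{eq:main} is new for closed manifolds as well.

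Our main tool is a homomorphism
\[
\indt\colon \RR_d^{\mathrm{Spin}}(\mathrm B\Gamma)\longrightarrow K_d^\Gamma(\underline E\Gamma)
\]
which is natural for all homomorphisms of groups. It can be computed by filling in the boundary with a psc orbifold. To define it, we deform any invariant psc metric on a proper cocompact $\Gamma$-manifold until its scalar curvature dominates a prescribed multiple of the energy density of an equivariant map to the unit sphere of $\ell^2(\Gamma)$. We then twist the Dirac operator by the Bott element of this Hilbert space.

The idea of enlarging a metric at small cost in weighted scalar curvature, with a conformal change at the end, is that of \cite{OAI26a,MWXYZ26}. In \cite{MWXYZ26} it is carried out one coordinate function at a time, on a family of copies of the universal cover. We need an equivariant deformation. We obtain it from a Ricci flow with a bounded forcing term, using Perelman's monotonicity \cite{Pe02} and estimates in the style of \cite{Si02}. No result of these recent preprints is used in our proofs. The use of a Hilbert space follows \cite{HKT98,HK01,KY12,GWY21}, and the mass term is modelled on \cite{F20}. The cycles which realise \eqref{eq:main} are those of \cite{XYZ17}.

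Section 2 fixes the bordism and homology groups, and Section 3 collects the index theory. The deformation is constructed in Section 4. We define the index in Section 5 and establish its properties in Section 6. Section 7 contains the geometric results and says what remains open.

\section{Relative Stolz psc sequence and torsion homology}

All groups are countable and discrete. For $\varphi\colon\Lambda\to\Gamma$ we write $\Omega_n(\varphi)$, $\Pos_n(\varphi)$ and $\RR_n(\varphi)$ for the relative spin groups of $\mathrm B\varphi$ defined in \cite[Section 2]{CSZ20}. The absolute groups are $\Omega_n(\Gamma)$, $\Pos_n(\Gamma)$ and $\RR_n(\Gamma)$. Each of the three functors has a long exact sequence of the pair, whose connecting map we call $\res$. There is also the natural exact Stolz sequence
\[
\Omega_{n+1}\longrightarrow \RR_{n+1}\xrightarrow{\ \partial\ }\Pos_n\longrightarrow\Omega_n .
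\]
We denote the image of $\partial$ by $P_n(\varphi)$ or $P_n(\Gamma)$.

A cycle for $\RR_d(\Gamma)$ is a compact spin $d$-manifold $W\to\mathrm B\Gamma$ with a psc metric on $\partial W$. It represents zero if the metric extends to a collared psc metric on a spin manifold $V\to \mathrm B\Gamma$ such that the closed manifold $W\cup V$ is null-bordant over $\mathrm B\Gamma$.

\begin{theorem}[Stolz {\cite[Theorem 1.1]{St98}}, see also \cite{RS01}]\label{thm:stolz}
Let $M$ be a compact connected spin manifold of dimension $n\geq5$ with fundamental group $\Gamma$. Let $g^\partial$ be a psc metric on its possibly empty boundary.
\begin{itemize}
\item[(a)] $g^\partial$ extends to a collared psc metric on $M$ if and only if $[M,g^\partial]=0$ in $\RR_n(\Gamma)$.
\item[(b)] If $g_0$ is such an extension, then every element of $\RR_{n+1}(\Gamma)$ has the form $[M\times[0,1];g_0,g]$ for another extension $g$.
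\end{itemize}
\end{theorem}

\begin{definition}
Let $F\Gamma\subset\C\Gamma$ be the span of the elements of finite order, with the conjugation action of $\Gamma$. Let $F_0^j\Gamma$ be the subspace of elements with coefficient sum zero on which $\gamma\mapsto\gamma^{-1}$ acts by $(-1)^j$. Let $H_*(\varphi;F_0^j)$ be the homology of the mapping cone of $C_*(\Lambda;F_0^j\Lambda)\to C_*(\Gamma;F^j_0\Gamma)$. The \emph{torsion homology} of $\varphi$ is
\[
\HH_n(\varphi)=\bigoplus_{j\geq2}H_{n+1-2j}(\varphi;F_0^j).
\]
The absolute group $\HH_n(\Gamma)$ is defined in the same way. Using only elements with $\gamma^m=1$, we obtain $\HH_n^m(\varphi)$ and $\HH^m_n(\Gamma)$.
\end{definition}

These groups have long exact sequences of the pair, and $\HH_n$ is the direct limit of the $\HH_n^m$. In the absolute case $\HH^m_n(\Gamma)$ is a direct summand of $\HH_n(\Gamma)$. The decomposition $F\Gamma=\C\cdot1\oplus F_0^0\Gamma\oplus F_0^1\Gamma$ is natural for all homomorphisms.

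\section{Index-theoretic preliminaries}

A \emph{$\Gamma$-manifold} is a manifold with a proper cocompact action of $\Gamma$. It may be disconnected, and the action need not be free. On a spin $\Gamma$-manifold the action lifts to the spin structure. All metrics are invariant, crossed products are maximal, and coefficient algebras are separable and nuclear.

We write $\mu\colon\Kt_*(\Gamma;A)\to K_*(A\rtimes\Gamma)$ for the assembly map, so that $\Kt_*(\Gamma)=K^\Gamma_*(\underline E\Gamma)$. A spin $\Gamma$-manifold $X^d$ without boundary has a bordism invariant Dirac class $[X]\in\Kt_d(\Gamma)$. We use the following known facts.

\begin{itemize}
\item[(K1)] If $A$ is a proper $\Gamma$-algebra, then $\mu$ is bijective \cite{GHT00,KS03}.

\item[(K2)] Every homomorphism $\varphi\colon\Lambda\to\Gamma$ induces maps $\varphi_*\colon\Kt_*(\Lambda;A)\to\Kt_*(\Gamma;A)$. They are functorial, natural in the $\Gamma$-algebra $A$, and compatible with $\mu$ and with external products. See \cite{MV03} for $A=\C$. In general, $\Kt_*(\Gamma;A)=K_*((\mathsf P\otimes A)\rtimes\Gamma)$ for the Dirac morphism $\mathsf P\to\C$ of \cite{MN06}. This morphism is an equivalence over the finite subgroups of $\Lambda$. Thus $\Kt_*(\Lambda;A)\cong\Kt_*(\Lambda;\mathsf P\otimes A)$, and $\varphi_*$ is assembly followed by the map of crossed products.

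\item[(K3)] The trace identifies $\Kt_0(\Z/m)\otimes\C=K_0(\C[\Z/m])\otimes\C$ with $\C[\Z/m]$. Let $\epsilon_m$ correspond to the standard generator of $\Z/m$. If $\gamma^m=1$, let $Z_\gamma$ be the centraliser of $\gamma$, and define $\pi_\gamma\colon Z_\gamma\times\Z/m\to\Gamma$ by $(z,k)\mapsto z\gamma^k$. We have $H_p(\Gamma;F\Gamma)=\bigoplus_{[\gamma]}H_p(Z_\gamma;\C)$. The maps $a\mapsto(\pi_\gamma)_*(\mathrm{ch}^{-1}(a)\times\epsilon_m)$ form an isomorphism \cite{Lu02,Ma04}
\[
c_\Gamma\colon\bigoplus_{p\equiv d\ (2)}H_p(\Gamma;F\Gamma)\longrightarrow\Kt_d(\Gamma)\otimes\C .
\]
The formula does not depend on $m$, so $c_\Gamma$ is natural for all homomorphisms. The classes of free $\Gamma$-manifolds lie in the summand of $\gamma=1$.
\end{itemize}

Next we recall the Bott element of $H=\ell^2(\Gamma)$, regarded as a real Hilbert space. Let $\mathcal A(H)$ be the algebra of \cite{HKT98,HK01}, with its grading forgotten. It is the direct limit of the algebras $C_0(\R)\hat\otimes C_0(H_0,\mathrm{Cl}(H_0))$ over the finite-dimensional subspaces $H_0\subset H$. Each $v\in H$ gives a self-adjoint unbounded multiplier $C_v$. If $v\in H_0$, it is Clifford multiplication by $(t,z-v)$ at the point $(t,z)\in\R\oplus H_0$. Even functions of $C_v$ are central, and $\gamma C_v=C_{\gamma v}$.

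Put $B=C_0(\R)\otimes\mathcal A(H)$ and $Z_v=C_v+is$, where $s$ is the coordinate of the new factor. Fix a smooth Bott projection
\[
\mathbf e(z)=\frac12\begin{pmatrix}1+\cos a&\bar z|z|^{-1}\sin a\\ z|z|^{-1}\sin a&1-\cos a\end{pmatrix},\qquad z\in\C,
\]
where $a=a(|z|)$ is $0$ near $0$ and $\pi$ for $|z|\geq1/5$. Let $e_v=\mathbf e(Z_v)\in M_2(B^+)$ and $e_\infty=\mathrm{diag}(0,1)$.

Over $H_0$, the function $e_v$ is the translate by $v$ of a fixed smooth function, whose derivatives in unit directions are bounded independently of $H_0$. So $v\mapsto e_v$ is smooth, equivariant and $L_0$-Lipschitz for a universal constant $L_0$. Let $b=[e_0]-[e_\infty]\in KK^\Gamma(\C,B)$.

\begin{proposition}\label{prop:bott}
For every $\Gamma$-algebra $A$, the product with $b$ is bijective on $\Kt_*(\Gamma;A)$ and injective on $K_*(A\rtimes\Gamma)$.
\end{proposition}
\begin{proof}
Up to Bott periodicity for $\R^2$, this product is induced by the inclusion $\mathcal A(0)\to\mathcal A(H)$. The inclusion has a left inverse in equivariant $E$-theory, the Dirac element of \cite{HKT98,HK01}; this does not require the action on $H$ to be proper. This gives injectivity. For a finite subgroup, the product with $b$ is an isomorphism in equivariant $K$-theory, by Bott periodicity for invariant finite-dimensional complex subspaces and continuity. The first assertion now follows from the going-down principle \cite{CEO04}.
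\end{proof}

Let $\iota\colon J\to B$ be the inclusion of the ideal generated by the central elements $z_v=(1/4-|Z_v|)_+$ with $|v|\geq1/2$. For these $v$ we have $e_v-e_\infty\in M_2(J)$. Moreover, $z_vz_w=0$ if $|v-w|\geq1/2$. Since $\langle\gamma v,w\rangle\to0$ as $\gamma\to\infty$, any two generators satisfy $z_{\gamma v}z_w=0$ for all but finitely many $\gamma$. So $\Gamma$ acts properly on the spectrum of the algebra generated by the $z_v$, and $J$ is a proper $\Gamma$-algebra.

We also need a secondary index which is stable under deformations that do not preserve collars. Let $X$ be a $\Gamma$-manifold without boundary. For an invariant function $U$, let $\lambda(g,U)$ be the lowest eigenvalue of $-4\Delta_g+\scal_g-U$ on invariant functions.

Suppose that $X$ is spin of even dimension $d$, and let $\omega$ be the grading operator. A \emph{twist} is a smooth equivariant map $e$ from $X$ to the projections in a matrix algebra over a unital $\Gamma$-algebra $A$. The twisted Dirac operator $D_e=eDe$ acts on equivariant sections with coefficients in $A\rtimes\Gamma$. It is regular and self-adjoint, with compact resolvent.

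For a smooth invariant function $h$, call $(g,h,e)$ \emph{admissible} if
\[
\lambda:=\lambda\big(g,\ 4|\dd h|-4h^2+4d^2\|\dd e\|^2\big)>0 .
\]
In that case $(D_e+h\omega)^2\geq\lambda/4$. Indeed,
\[
(D_e+h\omega)^2=\nabla^*\nabla+\tfrac14\scal+\mathcal R^e+h^2+c(\dd h)\omega,\qquad \|\mathcal R^e\|\leq d^2\|\dd e\|^2 .
\]
Also $\nabla^*\nabla\geq-\Delta\phi/\phi$ for the positive first eigenfunction $\phi$, as one sees by expanding $\int\phi^2\langle\nabla(\psi/\phi),\nabla(\psi/\phi)\rangle\geq0$.

For a constant $m>0$, the operator $D_e-m\omega$ is invertible too. The positive spectral projections $P$ of $D_e+h\omega$ and $P'$ of $D_e-m\omega$ differ by a compact operator. Let
\[
\theta(g,h,e)=[P]-[P']\in K_0(A\rtimes\Gamma)
\]
be their difference class. It is independent of $m$, additive under disjoint unions, and constant on admissible homotopies. It is natural in $A$, and for free actions it is natural under $X\mapsto\Gamma\times_\Lambda X$. If $h$ is a positive constant, it is the graph projection representative of the index $\mu[D_e]$.

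The class $\theta$ is also local: it depends only on the $r$-neighbourhood of $\{h\neq-m\}$, where $r$ depends only on positive lower bounds for $\lambda$ and $m$. To see this, approximate $P$ and $P'$ in norm by applying to both operators one function with compactly supported Fourier transform. The approximants have bounded propagation, and their difference is supported near $\{h\neq-m\}$. The difference class is represented by an idempotent which is a constant matrix plus polynomials in $P,P'$, each containing the factor $P-P'$ \cite[Section 6]{KY06}. Inserting the approximants gives an almost idempotent which represents $\theta$ and involves only the stated neighbourhood.

\begin{definition}\label{def:theta}
Let $W$ be a spin $\Gamma$-manifold of even dimension $d$ with boundary $Y$, and let $g$ be a metric on $Y$. Let $e$ be a twist on $W$ such that $\scal_g>4d^2\|\dd(e|_Y)\|^2$. Close up $W$ by a cylinder $Y\times[0,2\ell]$ and a spin $\Gamma$-manifold $V$ over which $e$ extends, for instance $V=-W$. Extend the metric and the twist so that they are products on the cylinder. Let $h$ be $m$ on $W$, decrease slowly to $-m$ along $Y\times[0,\ell]$, and be $-m$ from there on. Take first $m$ and then $\ell$ large, and put $\theta(W,g,e)=\theta(g,h,e)$.
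\end{definition}

Here $\scal+4h^2-4|\dd h|-4d^2\|\dd e\|^2$ has a positive lower bound independent of $\ell$. So by locality the class does not depend on $V$. By homotopy invariance it does not depend on the other choices, and it is unchanged by homotopies of $e$ which preserve the inequality on $Y$.

We extend $\theta$ linearly to formal differences of twists. Suppose that $A=I^+$ and that $E=e-e'$ has entries in $I$. Then $\theta(W,g,E)\in K_0(I\rtimes\Gamma)$ by split exactness. The same applies to tensor products of such differences.

\section{An equivariant deformation of psc metrics}

In this section $X$ is a $d$-dimensional $\Gamma$-manifold without boundary, not necessarily spin. A \emph{partition} is a smooth equivariant map $\xi$ from $X$ to the unit sphere of $\ell^2(\Gamma)$ with nonnegative coordinates. We write $|\dd\xi|^2=\tr_g\xi^*\langle\cdot,\cdot\rangle$.

\begin{theorem}\label{thm:deform}
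Let $U$ be a smooth invariant function and $\beta\geq0$ a smooth invariant symmetric $2$-tensor. Suppose that $\lambda(g_0,U+\tr_{g_0}\beta)>0$. For every $T\geq1$ there are a path of smooth metrics $g_t\geq g_0/(d+1)$, $t\in[0,1]$, starting at $g_0$, and a partition $\xi$ such that
\[
\lambda(g_t,U+\tr_{g_t}\beta)>0\ \text{ for all }t,\qquad
\lambda\big(g_1,U+\tr_{g_1}\beta+T|\dd\xi|^2_{g_1}\big)>0 .
\]
\end{theorem}

We may assume that $Q=X/\Gamma$ is connected. Write $\Sigma u=\sum_\gamma u\circ\gamma$. Integrals over $Q$ with respect to invariant measures are normalised by $\int_Q\Sigma u=\int_Xu$.

Fix a smooth function $p_0=e^{v_0}$ with $\Sigma p_0=1$ such that all derivatives of $v_0$ of positive order are bounded. To construct one, choose a compactly supported $c\geq0$ with $\Sigma c=1$ and a probability measure $\pi$ on $\Gamma$ of full support. Put $a=\sum_{k\geq1}2^{-k}\pi^{*k}$ and $p_0(x)=\sum_\gamma a(\gamma)c(\gamma^{-1}x)$. The bounds follow from $a(\gamma)\pi(s)\leq2a(\gamma s)$.

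A \emph{density} is a positive smooth function $p$ such that $\Sigma p$ is a constant, called its mass, and $\log(p/p_0)$ is bounded together with all its derivatives. Set
\[
I_g(p)=\Sigma\big(|\nabla p|^2/p\big).
\]
A density of mass $T$ gives the partition $\xi(x)=(\sqrt{p(\gamma^{-1}x)/T})_\gamma$, and $I_g(p)=4T|\dd\xi|^2$.

Write $\Ric_f=\Ric+\nabla^2f$. The first lemma produces a density of small energy when this tensor is almost positive in the $L^1$ sense. It is essential that its constants do not depend on the metric.

\begin{lemma}\label{lem:L1}
For $\alpha,\varepsilon>0$ there are $\sigma>0$ and $C_1\geq1$ with the following property. Let $g$ be a smooth metric with $|\dd v_0|_g\leq1$, and let $\nu=e^{-f}\mathrm{vol}_g$ be a smooth invariant measure with $\nu(Q)=1$. Suppose that
\[
\Ric_f\geq\alpha\,\dd v_0^2-\ell g,\qquad\int_Q\ell\,\dd\nu\leq\sigma
\]
for a continuous invariant function $\ell\geq0$. Then there is a density $p'\leq C_1p_0$ of mass one with $\int_QI_g(p')\,\dd\nu\leq\varepsilon$.
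\end{lemma}

\begin{proof}
All integrals and divergences refer to $\nu$, and unmarked integrals are over $X$. Fix $0<\delta<1$ and put $R=1/\delta$. Choose a smooth nondecreasing function $a_1$ on an interval $(-\infty,y_*)$, with $y_*=y_*(\delta)<\infty$, such that
\[
a_1(y)=0\ \text{ for }y\leq1/\delta,\qquad a_1'\leq\delta+a_1^2,\qquad a_1(y)\to\infty\ \text{ as }y\to y_* .
\]
Put $a(y)=\delta(1-e^{-y})+a_1(y)$ and $\sigma=\delta/(72R^2e^{y_*})$.

Choose $0<\kappa\leq1$ with $4\kappa\sup\ell\leq\delta$. Choose a smooth function $w$ on $[0,\infty)$ with $\kappa\leq w'\leq1$, such that $w(s)=s$ for $s\leq2R$ and $w'(s)=\kappa$ for $s\geq3R$. The function $\Psi(u)=\int_0^{|u|}w$ on $TX$ is fibrewise convex. For any function $v$, the vector field $Z=\Psi'(\nabla v)$ has length $w(|\nabla v|)$ and satisfies
\begin{equation}\label{eq:Z}
\begin{gathered}
|Z|^2\leq\langle Z,\nabla v\rangle,\qquad
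\tfrac12|Z|^2\leq\langle Z,\nabla v\rangle-\Psi(\nabla v),\\
|Z|^2\leq36R^2+2\kappa\langle Z,\nabla v\rangle .
\end{gathered}
\end{equation}

\emph{Step 1: the equation.} With $p=e^v$ and $y=v-v_0$, we solve
\begin{equation}\label{eq:pde}
\Div(pZ)=p\,a(y),\qquad\text{that is,}\qquad \Div Z+\langle Z,\nabla v\rangle=a(y).
\end{equation}
The second form is uniformly elliptic, with quadratic growth in the gradient. Its left-hand side is bounded for $v=v_0$, and $a$ increases from $-\infty$ to $\infty$. So there are constants $y_-<0<y_+<y_*$ such that $v_0+y_-$ is a subsolution and $v_0+y_+$ a supersolution.

Solve the Dirichlet problem with boundary value $y=0$ on an exhaustion of $X$ by smooth compact domains. The maximum principle gives $y_-\leq y\leq y_+$. Existence and interior estimates are those of \cite[Chapter 4]{LU68}, and the estimates are uniform by cocompactness. In the limit we obtain a solution on $X$ for which $y$ and all its derivatives are bounded. These bounds depend on $g$ and $f$. We use them only for smoothness and to integrate by parts. The bound $p\leq e^{y_*}p_0$ is uniform.

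\emph{Step 2: first estimates.} Testing \eqref{eq:pde} with $\psi(y)$ gives
\[
\int pa\,\psi(y)=-\int p\,\psi'(y)\langle Z,\nabla v-\nabla v_0\rangle .
\]
For $\psi=1$ we get $\delta\int p+\int pa_1=\delta$, so $\int p\leq1$.

Now take $\psi=a_1$. Since $aa_1\geq a_1^2$ and $\langle Z,\nabla v-\nabla v_0\rangle\geq|Z|^2-|Z|\geq-1/4$, we get $\int pa_1^2\leq\frac14\int pa_1'$. Together with $a_1'\leq\delta+a_1^2$, this gives $\int pa_1'\leq4\delta/3$. Since $pa'=\delta p_0+pa_1'$, it follows that
\begin{equation}\label{eq:aprime}
\int pa'\leq3\delta .
\end{equation}

For $\psi=y$ we use $ay\geq a_1/\delta$ and obtain
\begin{equation}\label{eq:entropy}
\delta^{-1}\int pa_1+\int p\langle Z,\nabla v\rangle\leq\int p\,Z(v_0)\leq\Big(\int p\,Z(v_0)^2\Big)^{1/2}.
\end{equation}
As $Z(v_0)^2\leq\langle Z,\nabla v\rangle$, this implies $\int p\langle Z,\nabla v\rangle\leq1$. By \eqref{eq:Z},
\begin{equation}\label{eq:error}
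\int p\,\ell|Z|^2\leq36R^2e^{y_*}\sigma+2\kappa\sup\ell\leq\delta .
\end{equation}

\emph{Step 3: the Bochner formula.} Every vector field satisfies
\[
\Div(\nabla_ZZ)=Z(\Div Z)+\tr(\nabla Z\circ\nabla Z)+\Ric_f(Z,Z).
\]
In our case $\nabla Z$ is the product of a positive matrix and a symmetric one, so the trace is nonnegative. Differentiating \eqref{eq:pde}, and writing $\Psi$ for $\Psi(\nabla v)$, we get
\[
Z(\Div Z)+\langle\nabla_ZZ,\nabla v\rangle=Z(a)-Z(\Psi).
\]
Also $-\int pZ(\Psi)=\int pa\Psi$ by \eqref{eq:pde}. Hence $\int\Div(p\nabla_ZZ)=0$ reads
\[
\int p\Big(\tr(\nabla Z\circ\nabla Z)+\Ric_f(Z,Z)+a'\langle Z,\nabla v-\nabla v_0\rangle+a\Psi\Big)=0 .
\]
We have $a+a'\geq0$ and $\Psi\geq0$. So by \eqref{eq:Z} the last two terms in the bracket add up to at least $a'(\frac12|Z|^2-|Z|)\geq a'(\frac14|Z|^2-1)$. Using \eqref{eq:aprime}, \eqref{eq:error} and $pa'\geq\delta p_0$, we find
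\begin{equation}\label{eq:bochner}
\int p\,\tr(\nabla Z\circ\nabla Z)+\alpha\int p\,Z(v_0)^2+\frac\delta4\int p_0|Z|^2\leq4\delta .
\end{equation}
Put $\delta_1=2\sqrt{\delta/\alpha}$. Now \eqref{eq:entropy} gives $\int pa_1\leq\delta\delta_1$ and $\int p|Z|^2\leq\delta_1$.

\emph{Step 4: removing large gradients.} Let $\chi=\chi_0(|\nabla v|/R)$, where $0\leq\chi_0\leq1$ is smooth, equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and has $|\chi_0'|\leq2$. Where $\chi\neq0$ we have $Z=\nabla v$. Therefore \eqref{eq:bochner} implies
\[
\int p|\nabla\chi|^2\leq16\delta/R^2,\qquad\int p_0(1-\chi^2)\leq16/R^2 .
\]
Put $q=\chi^2p$ and $\zeta=(1-\Sigma q)_+$. Test \eqref{eq:pde} with $\chi^2\zeta$. Since $\chi^2pZ=\nabla q-2\chi p\nabla\chi$, we obtain
\[
\int pa\chi^2\zeta=\int_Q|\nabla\zeta|^2+2\int\chi p\langle\nabla\chi,\nabla\zeta\rangle-2\int\zeta\chi p\langle Z,\nabla\chi\rangle .
\]
The left-hand side is at most $-\delta\int_Q\zeta^2+16\delta/R^2+\delta\delta_1$. On the right, $\Sigma q\leq1$ wherever $\nabla\zeta\neq0$. So the second term has absolute value at most $\frac12\int_Q|\nabla\zeta|^2+32\delta/R^2$. The third has absolute value at most $8\sqrt\delta/R$. Consequently
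\[
\tfrac12\int_Q|\nabla\zeta|^2+\delta\int_Q\zeta^2\leq\delta\delta_1+48\delta^3+8\delta^{3/2}.
\]

Finally let $u=(\chi\sqrt p,\ \zeta\sqrt{p_0},\ \sqrt{\delta p_0})$. The estimates above give $\int|\nabla u|^2\leq C\sqrt\delta$, with $C$ depending only on $\alpha$. Moreover $\Sigma|u|^2\geq\Sigma q+\zeta^2\geq3/4$. Replace $\zeta$ by a smooth invariant function close to it in $C^0\cap H^1$, so that still $\Sigma|u|^2\geq1/2$. Then $p'=|u|^2/\Sigma|u|^2$ is a density of mass one with $p'\leq2(e^{y_*}+3)p_0$. Radial projection in $\ell^2(\Gamma)$ shows that $\int_QI_g(p')\leq8\int|\nabla u|^2$. It remains to choose $\delta$ small in terms of $\alpha$ and $\varepsilon$.
\end{proof}

If the hypothesis of Lemma~\ref{lem:L1} fails, we will raise $\lambda$ by stretching the metric. The next lemma lets us do this for a uniform length of time, with a small amount of Ricci flow supplying compactness.

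Fix $r=d+3$. For a background metric $\bar g$, let $\Xi$ be the DeTurck vector field of $g$. Thus $L:=g^{ij}\bar\nabla_i\bar\nabla_j=\Delta_g+\Xi$ on functions.

\begin{lemma}\label{lem:flow}
There are $t_0\in(0,1]$ and $C_d$, depending only on $d$, with the following property. Let $\bar g$ be a smooth metric, and let $\eta>0$ be small enough in terms of $\bar g$. Let $k(t)$ be any piecewise constant family of smooth invariant tensors with $0\leq k\leq\bar g$. Then the solution of
\begin{equation}\label{eq:flow}
\partial_tg=\eta(-2\Ric_g+\mathcal L_\Xi g)+k,\qquad g(0)=\bar g,
\end{equation}
exists on $[0,t_0]$ and satisfies $\frac12\bar g\leq g\leq2\bar g$ and $|\bar\nabla g|\leq C_d\eta^{-1/2}$. It is bounded in $W^{2,1}_r(Q\times[0,t_0])$ independently of $k$.
\end{lemma}

\begin{proof}
Multiply $g$, $\bar g$ and $k$ by $\eta^{-1}$. This turns \eqref{eq:flow} into the same equation with $\eta=1$. For small $\eta$, the rescaled background is as close to Euclidean as we wish in normal coordinates on balls of radius $10$. In this proof, $C$ depends only on $d$.

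As long as $u=g-\bar g$ is small, the Ricci--DeTurck equation \cite[Section 2]{Sh89} reads
\[
\partial_tu=Lu+O(|\bar\nabla u|^2+1).
\]
Hence $(\partial_t-L)|u|^2\leq C|u|$ while $|u|$ stays below a dimensional constant. By the maximum principle, $|u|\leq Ct$ on $[0,t_0]$, provided that $t_0$ is small.

In normal coordinates we now have
\[
|(\partial_t-\Delta_{\R^d})u|\leq Ct_0|\partial^2u|+C|\partial u|^2+C .
\]
Let $t\leq t_0$ be a time of existence, and let $S$ be the supremum of $\|u\|_{W^{2,1}_r(B_1\times[0,t])}$ over all unit balls. It is finite by cocompactness. We apply the interior $L^r$ estimate for the heat equation with zero initial value \cite[Chapter IV]{LSU68}, together with the Gagliardo--Nirenberg inequality
\[
\big\||\partial u|^2\big\|_{L^r(B_2)}\leq C\|u\|_\infty\|u\|_{W^{2,r}(B_2)} .
\]
The result is $S\leq Ct_0S+C$. After decreasing $t_0$, we get $S\leq C$.

Since $r>d+2$, this bounds $u$ in $C^{1+\vartheta,(1+\vartheta)/2}$ for some $\vartheta>0$. Schauder estimates then continue the solution to $t_0$, and it is smooth on each interval on which $k$ is constant. Scaling back gives the assertions.
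\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deform}]
The statement is invariant under scaling. So we may assume that $|\dd v_0|^2_{g_0}\leq1/(d+2)$. Put
\[
\mathcal U(g,p)=U+\tr_g(\beta+\alpha g_0)+I_g(p),\qquad\Phi(g,p)=\lambda(g,\mathcal U(g,p)).
\]
Choose $0<\alpha\leq1$ so small that $\Phi(g_0,\alpha p_0)=:3\lambda_0>0$. Let $\varepsilon=\lambda_0/(2T+2)$. Take $\sigma$ and $C_1$ from Lemma~\ref{lem:L1}, and put $\tau=\min(1,\sigma/4)$. Starting from $(g_0,\alpha p_0)$, we raise the mass of $p$ to $T$ in finitely many stages, keeping $\Phi$ positive.

\emph{Step 1: one stage.} A stage starts at a smooth pair $(\bar g,\bar p)$ with $\max\tr_{\bar g}g_0<d+1$ and lasts for time $t_0$. A \emph{control} is a pair $(k,q)$, where $0\leq k\leq\bar g$ is smooth and invariant, and $q\leq C_1p_0$ is a density of mass $\tau$. We also allow the zero control $(0,0)$. For a piecewise constant control we solve \eqref{eq:flow} together with
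\[
\partial_tp=\eta Lp+q,\qquad p(0)=\bar p .
\]
The quotient $p/p_0$ is taken to be the bounded solution of the resulting linear parabolic equation. For fixed $\eta$, the maximum principle and the $L^r$ estimates bound $\log(p/p_0)$ in $C^{1+\vartheta,(1+\vartheta)/2}(X\times[0,t_0])$, independently of the control. The function $p$ remains a density. Its mass grows at rate $\tau$ under a nonzero control and is otherwise constant.

Write $\Box=\partial_t-\eta L$. The inverse metric satisfies
\[
\Box g^{ij}=-2\eta\,g^{ac}g^{bd}A^i_{ab}A^j_{cd}+\eta\,\overline{\mathrm{Rm}}*g^{-1}*g^{-1}-k^{ij},
\]
where $A$ is the difference of the two Levi-Civita connections. The first term is negative semidefinite. By the gradient bound of Lemma~\ref{lem:flow}, every fixed smooth invariant tensor $\beta'\geq0$ therefore satisfies
\begin{equation}\label{eq:trace}
\Box\tr_g\beta'\leq C\sqrt\eta-\langle\beta',k\rangle_g .
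\end{equation}
Here and below, $C$ depends on $\bar g$ and on the fixed data, but not on $\eta$ or on the control. In particular $\max\tr_gg_0$ grows by at most $C\sqrt\eta$. We take $\eta$ so small that it stays below $d+1$.

Bochner's formula along the Ricci flow gives
\[
\Box\frac{|\nabla p|^2}{p}=-2\eta p|\nabla^2\log p|^2-\frac{k(\nabla p,\nabla p)}p+\frac{2\langle\nabla p,\nabla q\rangle}p-\frac{q|\nabla p|^2}{p^2}\leq\frac{|\nabla q|^2}q ,
\]
where the last expression is read as $0$ for $q=0$.

Let $\phi>0$ be the normalised eigenfunction for $\Phi(g,p)$, and put $\nu=\phi^2\mathrm{vol}_g=e^{-f}\mathrm{vol}_g$. Perelman's first variation formula \cite[Section 1]{Pe02} reads
\[
\dot\Phi=-\int_Q\big(\langle\Ric_f,\dot g\rangle+\dot{\mathcal U}\big)\dd\nu .
\]
Write $-2\Ric+\mathcal L_\Xi g=-2\Ric_f+\mathcal L_{\Xi+\nabla f}\,g$ and use the diffeomorphism invariance of $\lambda$. This gives
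\[
\dot\Phi=\int_Q\big(2\eta|\Ric_f|^2-\langle\Ric_f,k\rangle-\Box\,\mathcal U\big)\dd\nu .
\]
Combining these formulas, we obtain
\begin{equation}\label{eq:rate}
\dot\Phi\geq\mathcal R(g,p;k,q)-C\sqrt\eta,\qquad
\mathcal R:=\int_Q\big(\langle\alpha g_0-\Ric_f,k\rangle-I_g(q)\big)\dd\nu .
\end{equation}

\emph{Step 2: a good control exists at every state.} Fix $\eta$. A \emph{state} is a pair $(g,p)$ such that $g$ is a $W^{2,r}$ metric with $\frac12\bar g\leq g\leq2\bar g$ and $\tr_gg_0\leq d+1$, and $\log(p/p_0)$ obeys the $C^{1+\vartheta}$ bound of Step 1. We claim that at every state some nonzero control has
\begin{equation}\label{eq:good}
\mathcal R>-2\varepsilon\tau .
\end{equation}
The eigenfunction $\phi$ is positive and lies in $W^{2,r}$, so $\Ric_f\in L^r$. Let $\ell\geq0$ be the negative part of the lowest eigenvalue of $\Ric_f-\alpha g_0$ with respect to $g$.

Suppose first that $\int_Q\ell\,\dd\nu\geq\sigma$. Let $k$ be half the $g$-orthogonal projection onto the negative eigenspaces. Then $0\leq k\leq\bar g$ and $\langle\alpha g_0-\Ric_f,k\rangle\geq\ell/2$. Approximate $k$ almost everywhere by smooth invariant tensors with the same bounds, and take $q=\tau p_0$. As $I_g(p_0)\leq1$, we get $\mathcal R\geq\sigma/3-\tau>0$.

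Suppose now that $\int_Q\ell\,\dd\nu<\sigma$. Approximate $(g,f)$ in $W^{2,r}$ by smooth normalised pairs. Close enough approximations satisfy the hypotheses of Lemma~\ref{lem:L1}, and they are uniformly close to $(g,f)$. We obtain a density $p'$ with $\int_QI_g(p')\dd\nu<2\varepsilon$. The control $(0,\tau p')$ satisfies \eqref{eq:good}.

\emph{Step 3: finitely many controls suffice.} Metrise the set of states by $C^1$ convergence of $g$ and local $C^1$ convergence of $p$. For a fixed control, $\mathcal R$ is continuous. Indeed, $\mathcal U(g,p)$ varies continuously in $C^0(Q)$. After one integration by parts, the quadratic form defining $\Phi$ involves only $g$, $\bar\nabla g$ and $\mathcal U$. Its lowest eigenvalue is simple, so $\phi$ varies continuously in $H^1(Q)$. After another integration by parts, $\mathcal R$ is a quadratic expression in $(\phi,\nabla\phi)$ whose coefficients depend continuously on $(g,\bar\nabla g)$.

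Let $\mathcal S_D$ be the compact set of states with $\|g\|_{W^{2,r}}\leq D$. By Lemma~\ref{lem:flow} we can choose $D$ such that every controlled solution spends time at most $t_0/2$ outside $\mathcal S_D$. The controlled solutions are uniformly equicontinuous in time.

By Step 2 and compactness, there are finitely many controls and a time $t_1>0$ with the following property. Starting from any point of $\mathcal S_D$, one of these controls satisfies \eqref{eq:good} for time $t_1$. Whenever the solution is in $\mathcal S_D$, apply such a control for time $t_1$, or until the stage ends. If the solution is then outside $\mathcal S_D$, apply the zero control until it returns. This rule switches only finitely often.

\emph{Step 4: iteration.} During a stage the mass grows by an amount between $\tau t_0/2$ and $1$. By \eqref{eq:rate} and \eqref{eq:good}, the loss in $\Phi$ up to any time is at most $2\varepsilon$ times the gain in mass, plus $C\sqrt\eta$. In the $i$-th stage choose $\eta$ so that the errors from \eqref{eq:trace} and \eqref{eq:rate} are at most $2^{-i}\min(1,\lambda_0)$.

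The constants $t_0$ and $\tau$ are the same in all stages. So after finitely many stages the mass lies in $[T,T+1]$. Throughout the process $\tr_gg_0<d+1$ and
\[
\Phi\geq3\lambda_0-2\varepsilon(T+1)-\lambda_0>0 .
\]
The concatenated path and the partition of the final density have the required properties.
\end{proof}

\begin{corollary}\label{cor:tame}
Let $d\geq3$ and $\scal_{g_0}>\tr_{g_0}\beta$. For every $T$, the metric $g_0$ is isotopic through psc metrics to a metric $g$ with $\scal_g>\tr_g\beta+T|\dd\xi|_g^2$ for some partition $\xi$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:deform} with $U=0$, and let $\mathcal Y_t=-4\frac{d-1}{d-2}\Delta_{g_t}+\scal_{g_t}$. This operator is positive. The positive invariant functions $u$ with $\mathcal Y_tu>0$ therefore form a nonempty open convex set. Choose such functions $u_t$ continuously, with $u_0=1$ and with $u_1$ the first eigenfunction of $\mathcal Y_1-\tr_{g_1}\beta-T|\dd\xi|^2_{g_1}$. The isotopy is $u_t^{4/(d-2)}g_t$.
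\end{proof}

\section{The $K$-homological secondary index}

Let $d\geq4$ be even, and fix $T=\max(1,8d^2L_0^2)$. Let $W$ be a $d$-dimensional spin $\Gamma$-manifold with a psc metric $g$ on its boundary $Y$.

A \emph{taming} consists of a metric $g'$ on $Y$, isotopic to $g$ through psc metrics, and a partition $\xi$ on $W$ such that $\scal_{g'}>T|\dd(\xi|_Y)|^2$. Tamings exist by Corollary~\ref{cor:tame}. Indeed, a partition on $Y$ extends to $W$ by taking convex combinations with any other partition and normalising. Note that a convex combination of two partitions has norm at least $1/\sqrt2$.

The difference $E_\xi=e_\xi-e_\infty$ has entries in $J$. By (K1) and Proposition~\ref{prop:bott}, the following definition makes sense.

\begin{definition}
The class $\indt(W,g)\in\Kt_0(\Gamma)$ is determined by
\[
\indt(W,g)\otimes b=\iota_*\mu^{-1}\theta(W,g',E_\xi).
\]
\end{definition}

For the moment this class may depend on the taming. It is additive under disjoint unions.

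\begin{proposition}\label{prop:glue}
Let $V$ be a spin $\Gamma$-manifold with boundary $-Y$ and with a collared psc metric extending $g$. For every taming, $\indt(W,g)=[W\cup_YV]$.
\end{proposition}

\begin{proof}
Since isotopic psc metrics are concordant, we may assume that the metric of $V$ extends $g'$. Use $V$ in Definition~\ref{def:theta}. We obtain
\[
X=W\cup(Y\times[0,2\ell])\cup V
\]
with a metric $g_0$ and a partition $\xi$, both products on the cylinder.

Let $0\leq\chi\leq1$ be supported in the cylinder and equal to $1$ on $Y\times[1,2\ell-1]$. Put $\beta=T\chi\,\xi^*\langle\cdot,\cdot\rangle$. There is $\kappa>0$ such that $\scal_{g_0}-\tr_{g_0}\beta>\kappa$ on the cylinder and on $V$. Choose a smooth invariant function $U<\scal_{g_0}-\tr_{g_0}\beta$ which equals $\kappa$ on $(Y\times[1,2\ell])\cup V$. The bounds for these data can be taken independent of $\ell$.

Choose $m$ so large that $U\geq-m^2$ and $(d+1)T|\dd\xi|^2_{g_0}\leq m^2$. Then choose $\ell$ and $h$ such that $4\sqrt{d+1}\,|\dd h|_{g_0}\leq\kappa$, with $h=m$ on $W\cup(Y\times[0,2])$.

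Theorem~\ref{thm:deform} gives a path $g_t\geq g_0/(d+1)$ and a partition $\xi'$ on $X$. For every $t$ we have
\[
4|\dd h|_{g_t}-4h^2+T|\dd\xi|^2_{g_t}\leq U+\tr_{g_t}\beta .
\]
On $Y\times[1,2\ell-1]$ this holds by the choice of $h$. Elsewhere it holds because $h=\pm m$.

Put $\xi_s=(1-s)\xi+s\xi'$ and $h_s=(1-s)h+sm$. Then $|\dd\xi_s|^2\leq|\dd\xi|^2+|\dd\xi'|^2$. Also $4|\dd h_s|_{g_1}-4h_s^2\leq U$, since $h_s=m$ wherever $U\neq\kappa$. It follows that the three homotopies
\[
(g_t,h,e_\xi),\qquad(g_1,h,e_{\xi_s}),\qquad(g_1,h_s,e_{\xi'})
\]
are admissible, with twists over $J^+$. So are the corresponding homotopies with the twist $e_\infty$. They end with the constant mass $m$. Therefore
\[
\theta(W,g',E_\xi)=\mu(x),\qquad x=[D_{e_{\xi'}}]-[D_{e_\infty}]\in\Kt_0(\Gamma;J).
\]
Over $B$, the homotopy $e_{s\xi'}$ joins $e_{\xi'}$ to the constant projection $e_0$. Hence $\iota_*x=[X]\otimes b$, which proves the proposition.
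\end{proof}

Apply the proposition to $W\sqcup-W$ and $V=Y\times[0,1]$, with unrelated tamings on the two copies. The double of $W$ bounds, so
\[
\indt(W,g)+\indt(-W,g)=0 .
\]
Keeping the second taming fixed shows that $\indt(W,g)$ does not depend on the first.

For odd $d\geq3$, we apply the construction to the $(\Gamma\times\Z)$-manifold $W\times\R$. We then project to the second summand of $\Kt_{d+1}(\Gamma\times\Z)=\Kt_{d+1}(\Gamma)\oplus\Kt_d(\Gamma)$. This projection is natural and sends $[X\times\R]$ to $[X]$. So Proposition~\ref{prop:glue} holds in this case too.

\section{Basic properties of the secondary index}

\begin{theorem}\label{thm:index}
For $d\geq3$, the construction gives homomorphisms
\[
\indt\colon\RR_d(\Gamma)\to\Kt_d(\Gamma)
\]
with the following properties.
\begin{itemize}
\item[(a)] If the boundary of a spin $\Gamma$-manifold $W$ is filled by a psc spin $\Gamma$-manifold $V$ as in Proposition~\ref{prop:glue}, then $\indt(W,g)=[W\cup V]$. The actions need not be free. In particular, $[X]=0$ for every psc spin $\Gamma$-manifold $X$ without boundary.
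\item[(b)] For every $\varphi\colon\Lambda\to\Gamma$ we have $\indt\circ\varphi_*=\varphi_*\circ\indt$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is Proposition~\ref{prop:glue}; for its last assertion take $W=\varnothing$. By (a), the index vanishes on the cycles which represent zero in $\RR_d(\Gamma)$. So it descends to this group.

For (b) we may assume that $d$ is even. Let $W$ be a free spin $\Lambda$-manifold with boundary $Y$, and put $W'=\Gamma\times_\Lambda W$. Apply Corollary~\ref{cor:tame} first to $\partial W'$ and then to $Y$, taking for $\beta$ in the second step the tensor produced in the first. We obtain partitions $\xi_1$ on $W$ and $\xi_2$ on $W'$, and a metric $g'$ isotopic to $g$, such that on the boundary
\[
\scal_{g'}>T\big(|\dd\xi_1|^2+|\dd\xi_2|^2\big).
\]
We regard $\xi_2$ also as a $\Lambda$-equivariant map $W\to\ell^2(\Gamma)$. Subscripts on $b$, $B$ and $J$ indicate the group.

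Let $E$ be a twist on $W$, or a formal difference of twists, with coefficients in a $\Lambda$-algebra $A$. Assume that its twists satisfy $\|\dd e\|\leq L_0|\dd\xi_2|$ on $Y$. By the choice of $T$, Definition~\ref{def:theta} applies to $E_{\xi_1}\otimes E$. Since $J_\Lambda\otimes A$ is proper, we can define $\Theta(E)\in\Kt_0(\Lambda;A)$ by
\[
b_\Lambda\otimes\Theta(E)=\iota_*\mu^{-1}\theta(W,g',E_{\xi_1}\otimes E).
\]
This class is natural in $A$ and invariant under homotopies of such $E$. By definition, $\Theta(1)=\indt(W,g)$.

Apply $\mu$ to the defining equation, and use the homotopy $s\xi_1$ over $B_\Lambda$. This gives $b_\Lambda\otimes\mu\Theta(E)=b_\Lambda\otimes\theta(W,g',E)$. By the injectivity in Proposition~\ref{prop:bott},
\[
\mu\Theta(E)=\theta(W,g',E).
\]

Now take $E=E_{\xi_2}$ and $A=J_\Gamma$. By (K2) and the naturality of $\theta$,
\[
\mu\big(\varphi_*\Theta(E_{\xi_2})\big)=\theta(W',g',E_{\xi_2}).
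\]
The homotopy $s\xi_2$ over $B_\Gamma$ gives $\iota_*\Theta(E_{\xi_2})=\Theta(1)\otimes b_\Gamma$. Hence
\[
\indt(W',g)\otimes b_\Gamma=\iota_*\varphi_*\Theta(E_{\xi_2})=\varphi_*\indt(W,g)\otimes b_\Gamma .
\]
Proposition~\ref{prop:bott} allows us to cancel $b_\Gamma$.
\end{proof}

We now pass from $\RR_{n+1}$ to $\Pos_n$. By (K3), the group $\HH_n(\Gamma)$ is a natural direct summand of $\Kt_{n+1}(\Gamma)\otimes\C$. Let $\mathrm{pr}$ denote the projection onto it.

\begin{proposition}\label{prop:rho}
For $n\geq3$ there are linear maps $\rho\colon\Pos_n(\Gamma)\otimes\C\to\HH_n(\Gamma)$, natural for all homomorphisms, such that $\rho\circ\partial=\mathrm{pr}\circ\indt$.
\end{proposition}

\begin{proof}
Products of manifolds give a natural isomorphism
\[
\Omega_n(\Gamma)\otimes\C=\bigoplus_p\Omega_p^{\mathrm{fr}}(\mathrm B\Gamma)\otimes\Omega^{\mathrm{Spin}}_{n-p}\otimes\C .
\]
Let $\Omega_n'(\Gamma)$ be the subspace in which the second factor lies in the kernel of the $\widehat A$-genus. By (K3), it is the kernel of the map to $\Kt_n(\Gamma)\otimes\C$. So by Theorem~\ref{thm:index}(a), it contains the class $[x]$ of every $x\in\Pos_n(\Gamma)\otimes\C$.

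The kernel of the $\widehat A$-genus has a rational basis of psc manifolds \cite[Corollary B]{GL80}. Fix such a basis and psc metrics on its members. Take product metrics in which the framed factor is scaled up. This defines a natural section $\varsigma\colon\Omega'_n(\Gamma)\to\Pos_n(\Gamma)\otimes\C$ of the forgetful map.

Write $x-\varsigma[x]=\partial w$ and put $\rho(x)=\mathrm{pr}\,\indt(w)$. The element $w$ is determined up to classes of closed manifolds. By Theorem~\ref{thm:index}(a) and (K3), these are killed by $\mathrm{pr}\circ\indt$. Naturality follows from Theorem~\ref{thm:index}(b).
\end{proof}

\section{Geometric application}

We first realise torsion homology by psc manifolds, following \cite{BZ18,XYZ17}. We need the following result of Xie, Yu and Zeidler \cite[Section 3.2]{XYZ17}. For $m,j\geq2$, consider the closed $2j$-dimensional spin $\Z/m$-manifolds on which the action is free outside an invariant submanifold of codimension $4$. Their equivariant indices span the $(-1)^j$-eigenspace of inversion in $\Kt_0(\Z/m)\otimes\C$.

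\begin{proposition}\label{prop:realise}
For $m\geq2$ there are natural linear maps
\[
s_m\colon\HH_n^m(\varphi)\to P_n(\varphi)\otimes\C,\qquad s_m\colon\HH_n^m(\Gamma)\to P_n(\Gamma)\otimes\C .
\]
Up to sign, they map the long exact sequence of the pair for $\HH^m$ to that for $\Pos\otimes\C$. In the absolute case, $\rho\circ s_m$ is the inclusion $\HH_n^m(\Gamma)\subset\HH_n(\Gamma)$.
\end{proposition}

\begin{proof}
In each of the $\Z/m$-manifolds above, a tubular neighbourhood of the submanifold has a collared invariant psc metric, with small torpedo metrics in the fibres. The action on its complement is free, so the complement is a cycle for $\RR_{2j}(\Z/m)$. By Theorem~\ref{thm:index}(a), there is a linear combination $u_j$ of such cycles with
\[
\indt(u_j)=\tfrac12\big(\epsilon_m+(-1)^j\epsilon_m^{-1}\big).
\]

Let $\mathcal L_m\Gamma$ be the classifying space of the groupoid of homomorphisms $\Z/m\to\Gamma$ and their conjugations. It is homotopy equivalent to the disjoint union of the spaces $\mathrm BZ_\gamma$ over the conjugacy classes with $\gamma^m=1$. There is an evaluation map
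\[
\mathrm{ev}\colon\mathcal L_m\Gamma\times\mathrm B\Z/m\to\mathrm B\Gamma ,
\]
which is natural in $\Gamma$ and is given on these components by $\pi_\gamma$.

The $j$-th summand of $\HH_n^m(\varphi)$ is a natural direct summand of
\[
H_{n+1-2j}(\mathcal L_m\varphi;\C)=\Omega^{\mathrm{fr}}_{n+1-2j}(\mathcal L_m\varphi)\otimes\C .
\]
On it we put $s_m(a)=\mathrm{ev}_*(a\times\partial u_j)$. The product carries a product metric in which the framed factor is collared and scaled up. Any two sufficiently large choices give isotopic psc metrics, and the same construction applies to bordisms. So $s_m$ is well defined, natural and compatible with boundaries. Its values lie in $P_n\otimes\C$ because $\partial u_j$ is null-bordant. The absolute map is defined in the same way.

In the absolute case, $s_m(a)=\pm\partial\,\mathrm{ev}_*(a\times u_j)$. Consider a framed manifold over $\mathrm BZ_\gamma$. The product of its $Z_\gamma$-cover with each of the tubular neighbourhoods is a psc filling for the group $Z_\gamma\times\Z/m$. So Theorem~\ref{thm:index}(a) computes the index over this group as an external product. By Theorem~\ref{thm:index}(b) and (K3),
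\[
\indt\mathrm{ev}_*(a\times u_j)=c_\Gamma\big(\tfrac12(a+(-1)^j\bar a)\big)=c_\Gamma(a),
\]
where the bar denotes inversion. After adjusting the sign of $s_m$ on each summand, the last assertion follows from Proposition~\ref{prop:rho}.
\end{proof}

\begin{theorem}\label{thm:rank}
Let $\varphi\colon\Lambda\to\Gamma$ be any homomorphism of countable groups. If $a\in\HH_n^m(\varphi)$ has nonzero image in $\HH_n(\varphi)$, then $s_m(a)\neq0$. Consequently, for every $n$,
\[
\operatorname{rank}P_n(\varphi)\geq\dim\HH_n(\varphi),\qquad\operatorname{rank}P_n(\Gamma)\geq\dim\HH_n(\Gamma).
\]
\end{theorem}

\begin{proof}
The torsion homology vanishes for $n\leq2$, so let $n\geq3$. In the absolute case, $s_m$ is injective by Proposition~\ref{prop:realise}.

Let $a\in\HH_n^m(\varphi)$ satisfy $s_m(a)=0$. Then $s_m(\res\,a)=0$ in $\Pos_{n-1}(\Lambda)\otimes\C$, and therefore $\res\,a=0$. So $a$ is the image of some $a'\in\HH_n^m(\Gamma)$. The element $s_m(a')$ vanishes in $\Pos_n(\varphi)\otimes\C$. Hence it equals $\varphi_*x$ for some $x\in\Pos_n(\Lambda)\otimes\C$. In $\HH_n(\Gamma)$ we obtain
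\[
a'=\rho(s_m(a'))=\rho(\varphi_*x)=\varphi_*\rho(x).
\]
Thus $a$ maps to zero in $\HH_n(\varphi)$.

Every finite-dimensional subspace of $\HH_n(\varphi)$ lifts to some $\HH^m_n(\varphi)$, and we have shown that $s_m$ is injective on the lift. The inequality follows.
\end{proof}

Now let $M$ be a compact connected spin manifold with connected boundary $N$, and let $\varphi\colon\Lambda\to\Gamma$ be the map $\pi_1(N)\to\pi_1(M)$. We also allow $N=\varnothing$. In that case $\Lambda=1$, and all relative groups are read as absolute ones.

Let $\mathcal R^+(M,N)$ be the space of collared psc metrics. Two such metrics are called \emph{bordant} if they have the same image under $\cl\colon\mathcal R^+(M,N)\to\Pos_n(\varphi)$.

Every mapping class of $M$ has a representative fixing a base point in $N$, or in $M$ if $N$ is empty. It induces compatible automorphisms of $\Lambda$ and $\Gamma$, well defined up to a simultaneous conjugation. So $\pi_0\Diff(M)$ acts on $\HH_n(\varphi)$.

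\begin{theorem}\label{thm:geom}
Suppose that $n=\dim M\geq6$ and $\mathcal R^+(M,N)\neq\varnothing$.
\begin{itemize}
\item[(a)] The bordism classes of metrics on $M$ form a coset of $P_n(\varphi)$, a group of rank at least $\dim\HH_n(\varphi)$. In particular, if $\HH_n(\varphi)\neq0$, then there are infinitely many bordism classes, and $\pi_0(\mathcal R^+(M,N))$ is infinite.
\item[(b)] Suppose that the coinvariants $\HH_n(\varphi)_G$ are nonzero for some subgroup $G\subset\pi_0\Diff(M)$ of finite index. Then there are infinitely many orbits of $\Diff^{\mathrm{Spin}}(M)$ such that metrics in different orbits are not bordant. Moreover, $\pi_0(\mathcal R^+(M,N)/\Diff(M))$ is infinite.
\end{itemize}
The assertions of infinitude also hold for $n=5$, provided that the nonzero class in the hypothesis comes from $\HH_5(\Gamma)$.
\end{theorem}

\begin{proof}
Fix $g_0\in\mathcal R^+(M,N)$. All differences $\cl(g)-\cl(g_0)$ lie in $P_n(\varphi)$. Nearby collared psc metrics are isotopic through such metrics, so $\cl$ is locally constant. Part (a) therefore follows from Theorem~\ref{thm:rank} and the next claim.

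\medskip\noindent\underline{Claim A:} Every $x\in P_n(\varphi)$ has the form $\cl(g)-\cl(g_0)$. If $x$ comes from $P_n(\Gamma)$, this also holds for $n=5$.
\medskip

The second assertion is Theorem~\ref{thm:stolz}(b). For the first, write $x=\partial w$ with $w\in\RR_{n+1}(\varphi)$. Since $\dim N\geq5$, Theorem~\ref{thm:stolz}(b) gives a psc metric $g^\partial$ on $N$ such that the cylinder from $g_0|_N$ to $g^\partial$ represents $\res\,w$. Here the cylinder is oriented as a face of $M\times[0,1]$.

Since $\varphi_*\res\,w=0$, we have $[M,g^\partial]=[M,g_0|_N]=0$ in $\RR_n(\Gamma)$. By Theorem~\ref{thm:stolz}(a), the metric $g^\partial$ extends to some $g'\in\mathcal R^+(M,N)$. The cylinder $M\times[0,1]$ now defines $w'\in\RR_{n+1}(\varphi)$ with
\[
\partial w'=\cl(g')-\cl(g_0),\qquad\res\,w'=\res\,w .
\]
So $w-w'$ comes from $\RR_{n+1}(\Gamma)$. One more application of Theorem~\ref{thm:stolz}(b) gives $g$ with $\cl(g)-\cl(g')=\partial(w-w')$. This proves Claim A.

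For (b), we may replace $G$ by a subgroup of finite index, since the new coinvariants surject onto the old ones. So we assume that $G$ preserves the orientation and the spin structure. The group $G$ is countable. Let $\mathbb F$ be the free group on a set of base point preserving representatives of its elements. Put
\[
\varphi'\colon\Lambda\rtimes\mathbb F\to\Gamma\rtimes\mathbb F .
\]

\medskip\noindent\underline{Claim B:} Some $x\in P_n(\varphi)$ has an image of infinite order in $\Pos_n(\varphi')$.
\medskip

The torsion elements of the two semidirect products lie in $\Lambda$ and $\Gamma$. Since $\mathbb F$ is free, the Wang sequence shows that $\HH_n(\varphi)_G\to\HH_n(\varphi')$ is injective. So some $a\in\HH^m_n(\varphi)$ has nonzero image in $\HH_n(\varphi')$. By naturality and Theorem~\ref{thm:rank} for $\varphi'$, the image of $s_m(a)$ in $\Pos_n(\varphi')\otimes\C$ is nonzero. This proves Claim B. If $a$ comes from $\HH^m_n(\Gamma)$, then $x$ can be chosen to come from $P_n(\Gamma)$.

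By Claim A, there are metrics $g_k$ with $\cl(g_k)=\cl(g_0)+kx$ for all $k\in\Z$. Their images in $\Pos_n(\varphi')$ are pairwise different. The automorphisms induced by $G$ become inner in the semidirect products. Hence $g$ and $\psi^*g$ have the same image in $\Pos_n(\varphi')$ whenever $[\psi]\in G$. So $G$ has infinitely many orbits on the set of bordism classes, and therefore also on $\pi_0(\mathcal R^+(M,N))$. Since $G$ has finite index, (b) follows.
\end{proof}

Homology in degrees zero and one gives the following explicit conditions.

\begin{corollary}\label{cor:explicit}
Let $n=\dim M\geq5$ and $\mathcal R^+(M,N)\neq\varnothing$. In each of the following cases, $M$ carries infinitely many pairwise non-bordant collared psc metrics.
\begin{itemize}
\item[(i)] $n\equiv3\pmod4$, and some $\gamma\in\Gamma$ of finite order is not conjugate to the image of any element of finite order of $\Lambda$.
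\item[(ii)] $n\equiv1\pmod4$, and there is $\gamma$ as in (i) which is not conjugate to $\gamma^{-1}$.
\item[(iii)] $n\equiv0\pmod4$, and there are $\lambda,\lambda'\in\Lambda$ of finite order whose images are conjugate in $\Gamma$, while $\lambda$ is conjugate in $\Lambda$ to neither $\lambda'$ nor its inverse.
\item[(iv)] $n\equiv2\pmod4$, and some $\lambda\in\Lambda$ of finite order is not conjugate to its inverse, while $\varphi(\lambda)$ is.
\end{itemize}
The conclusions of Theorem~\ref{thm:geom}(b) always hold in case (i). They hold in case (ii) if $\gamma$ is not conjugate into $\varphi(\Lambda)$, and in particular if $M$ is closed.
\end{corollary}

\begin{proof}
The group $H_0(\varphi;F_0^j)$ is the cokernel of
\[
H_0(\Lambda;F_0^j\Lambda)\to H_0(\Gamma;F_0^j\Gamma),
\]
and $H_1(\varphi;F_0^j)$ surjects onto its kernel. In cases (i) and (ii), the cokernel contains the nonzero class $\gamma+\gamma^{-1}-2\cdot1$ or $\gamma-\gamma^{-1}$, respectively. In cases (iii) and (iv), the kernel contains the nonzero class $\lambda+\lambda^{-1}-\lambda'-\lambda'^{-1}$ or $\lambda-\lambda^{-1}$, respectively. In each case $\HH_n(\varphi)\neq0$, and Theorem~\ref{thm:geom} applies.

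In case (i), add up the coefficients of all elements of finite order which are not conjugate to images of elements of finite order. This is a nonzero functional on $H_0(\varphi;F_0^0)$, and it is invariant under all mapping classes. So Theorem~\ref{thm:geom}(b) applies.

For the last assertion, put $\Gamma'=\Gamma*_{\varphi(\Lambda)}\Gamma$. As in \cite{CSZ20}, doubling defines a homomorphism $\Pos_n(\varphi)\to\Pos_n(\Gamma')$. Compose it with $\rho$ and with the projection to $H_0(\Gamma';F_0^1\Gamma')$, and call the result $\varrho$. Its values are finite linear combinations of conjugacy classes. By naturality, the $\ell^1$-norm of $\varrho(\cl(g))$ is constant on the orbits of $\Diff^{\mathrm{Spin}}(M)$.

Let $\gamma_1,\gamma_2\in\Gamma'$ be the two copies of $\gamma$, and let $m$ be its order. By Proposition~\ref{prop:realise},
\[
\varrho\big(s_m(\gamma-\gamma^{-1})\big)=(\gamma_1-\gamma_1^{-1})-(\gamma_2-\gamma_2^{-1}).
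\]
The element $\gamma_1$ fixes exactly one vertex of the Bass--Serre tree. So it is conjugate to none of the other three elements, and this class is nonzero. Hence $\varrho(x)\neq0$ for some $x$ coming from $P_n(\Gamma)$. By Claim A there are metrics $g_k$ with $\cl(g_k)=\cl(g_0)+kx$, and the norms of $\varrho(\cl(g_k))$ are unbounded. Since $\Diff^{\mathrm{Spin}}(M)$ has finite index in $\Diff(M)$, the conclusions follow.
\end{proof}

\begin{remark}
A nontrivial relative torsion element in the sense of \cite{CSZ20} lies outside the normal closure of $\varphi(\Lambda)$, so it satisfies (i). Thus Corollary~\ref{cor:explicit} contains the main theorem of that paper. In cases (i) and (ii) the classes come from $P_n(\Gamma)$, so all the metrics can be chosen to agree with $g_0$ on the boundary.
\end{remark}

\begin{remark}
We do not prove that \eqref{eq:main} is an equality. To our knowledge, no upper bound for the left-hand side is known in high dimensions, even for trivial groups. We also do not know whether the hypothesis on coinvariants in Theorem~\ref{thm:geom}(b) can be replaced by $\HH_n(\varphi)\neq0$ in general. Finally, we have worked with complex $K$-theory. So Theorem~\ref{thm:index}(a) extends the complex form of the vanishing theorem of \cite{MWXYZ26} to proper actions and to manifolds with boundary, but it does not contain the real form.
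\end{remark}

\begin{thebibliography}{MWXYZ26}

\bibitem[BZ18]{BZ18} N.~B\'arcenas and R.~Zeidler, \emph{Positive scalar curvature and low-degree group homology}, Ann. K-Theory \textbf{3} (2018).

\bibitem[BG95]{BG95} B.~Botvinnik and P.~B.~Gilkey, \emph{The eta invariant and metrics of positive scalar curvature}, Math. Ann. \textbf{302} (1995).

\bibitem[CSZ20]{CSZ20} S.~Cecchini, M.~Seyedhosseini and V.~F.~Zenobi, \emph{Relative torsion and bordism classes of positive scalar curvature metrics on manifolds with boundary}, arXiv:2009.13718.

\bibitem[CEO04]{CEO04} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem[F+20]{F20} H.~Fukaya, M.~Furuta, S.~Matsuo, T.~Onogi, S.~Yamaguchi and M.~Yamashita, \emph{The Atiyah--Patodi--Singer index and domain-wall fermion Dirac operators}, Comm. Math. Phys. \textbf{380} (2020).

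\bibitem[GWY21]{GWY21} S.~Gong, J.~Wu and G.~Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem[GL80]{GL80} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem[GHT00]{GHT00} E.~Guentner, N.~Higson and J.~Trout, \emph{Equivariant $E$-theory for $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{148} (2000).

\bibitem[HK01]{HK01} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001).

\bibitem[HKT98]{HKT98} N.~Higson, G.~Kasparov and J.~Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. \textbf{135} (1998).

\bibitem[KS03]{KS03} G.~Kasparov and G.~Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. \textbf{158} (2003).

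\bibitem[KY06]{KY06} G.~Kasparov and G.~Yu, \emph{The coarse geometric Novikov conjecture and uniform convexity}, Adv. Math. \textbf{206} (2006).

\bibitem[KY12]{KY12} G.~Kasparov and G.~Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. \textbf{16} (2012).

\bibitem[LSU68]{LSU68} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem[LU68]{LU68} O.~A.~Ladyzhenskaya and N.~N.~Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem[L\"u02]{Lu02} W.~L\"uck, \emph{The relation between the Baum--Connes conjecture and the trace conjecture}, Invent. Math. \textbf{149} (2002).

\bibitem[MWXYZ26]{MWXYZ26} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu and B.~Zhu, \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.

\bibitem[Ma04]{Ma04} M.~Matthey, \emph{The Baum--Connes assembly map, delocalization and the Chern character}, Adv. Math. \textbf{183} (2004).

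\bibitem[MN06]{MN06} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006).

\bibitem[MV03]{MV03} G.~Mislin and A.~Valette, \emph{Proper group actions and the Baum--Connes conjecture}, Birkh\"auser, 2003.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem[Pe02]{Pe02} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[PS07]{PS07} P.~Piazza and T.~Schick, \emph{Groups with torsion, bordism and rho invariants}, Pacific J. Math. \textbf{232} (2007).

\bibitem[RS01]{RS01} J.~Rosenberg and S.~Stolz, \emph{Metrics of positive scalar curvature and connections with surgery}, Surveys on surgery theory, Vol.~2, Princeton Univ. Press, 2001.

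\bibitem[Sh89]{Sh89} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\bibitem[Si02]{Si02} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[St98]{St98} S.~Stolz, \emph{Concordance classes of positive scalar curvature metrics}, preprint.

\bibitem[WY15]{WY15} S.~Weinberger and G.~Yu, \emph{Finite part of operator $K$-theory for groups finitely embeddable into Hilbert space and the degree of nonrigidity of manifolds}, Geom. Topol. \textbf{19} (2015).

\bibitem[XY17]{XY17} Z.~Xie and G.~Yu, \emph{Higher rho invariants and the moduli space of positive scalar curvature metrics}, Adv. Math. \textbf{307} (2017).

\bibitem[XYZ17]{XYZ17} Z.~Xie, G.~Yu and R.~Zeidler, \emph{On the range of the relative higher index and the higher rho-invariant for positive scalar curvature}, arXiv:1712.03722.

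\end{thebibliography}
\end{document}
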